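\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{\mathrm{O}}
\newcommand{\tOh}{\widetilde{\mathrm{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hop}{hop}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mate}{mate}

\title{\bfseries\boldmath Space-Efficient Graph Traversal:\\
Undirected Connectivity in $\Oh(m^{1+\eps})$ Time\\ and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
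For every fixed $\eps>0$, we give a randomised algorithm that lists the connected components of a read-only undirected (multi)graph with $n$ vertices and $m$ edges in $\Oh((n+m)^{1+\eps})$ time, using $(\lg(n+m))^{\Oh(1/\eps)}$ bits of working memory. The adjacency arrays are assumed to be sorted or to carry cross pointers.
In this model, the best previous bound with $S$ bits was $\tOh(m+n^2/S)$ time, even for deciding whether two given vertices are connected. The trade-off between time and space for undirected connectivity, studied since 1979, thus all but disappears.
Within the same bounds, we decide whether a directed or undirected multigraph is Eulerian, and we write out a closed walk through all edges of a connected undirected graph.
The algorithm shrinks the graph repeatedly without storing it, by adding shortcuts and cutting an Eulerian multigraph into random trails.
\end{abstract}

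\section{Introduction.}
\label{s:introduction}

The \emph{connected components} of an undirected graph are its maximal sets of mutually reachable vertices. Depth-first search finds them in linear time, but it keeps a mark for every vertex. A random walk decides whether two vertices are connected with only $\Oh(\lg n)$ bits, but needs $\Theta(nm)$ steps in the worst case~\cite{AKLLR}. (We write $\lg=\log_2$.) Aleliunas, Karp, Lipton, Lov\'asz, and Rackoff~\cite{AKLLR} asked in 1979 what lies between these extremes.

The same question underlies recent work on Eulerian cycles. Ismaili Alaoui, Plump, and Wild~\cite{IPW} showed that Hierholzer's algorithm runs in linear time on directed graphs with a few words per vertex, and Grigorescu et al.~\cite{GINSW} achieved this for undirected graphs. Going far below one bit per vertex meets a basic obstacle. For sparse graphs, it was not known how to decide even \emph{whether} an Eulerian cycle exists in almost linear time and $n^{0.99}$ bits, because this requires a connectivity test.

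In this paper, we remove that obstacle. Let $N=n+2m$. For every fixed $\eps>0$, our algorithm runs in
\[
  \Oh(N^{1+\eps})\ \text{time}\qquad\text{and}\qquad(\lg N)^{\Oh(1/\eps)}\ \text{bits of working memory},
\]
and with high probability it writes the components one after another, each vertex exactly once (Theorem~\ref{t:main}). Another choice of parameters gives $N^{1+o(1)}$ time and $N^{o(1)}$ bits. The input is read-only, the output is a write-only stream, and stored random bits count as working memory. We assume that from one entry of an edge in the adjacency arrays we can quickly find its other entry. This holds for sorted arrays, for arrays with cross pointers, and for arbitrary arrays of bounded length.

To our knowledge, no earlier classical algorithm decides connectivity in $\Oh(n^{1.99})$ time and polylogarithmic space, even on graphs of maximum degree three.

\subsection{Known Trade-Offs.}

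Broder, Karlin, Raghavan, and Upfal~\cite{BKRU} store a random set of \emph{landmark} vertices and join them by short random walks. With $S$ bits, they decide $s$--$t$ connectivity in $\tOh(m^2/S)$ time, where $\tOh$ hides polylogarithmic factors. This was improved by Barnes and Feige~\cite{BF}, then to $\tOh(mn/S)$ by Feige~\cite{Feige}, and then to $\tOh(m+n^2/S)$ by Kosowski~\cite{Kosowski}, whose input model is the one we use. The account given in November 2026 by Aryanfard et al.~\cite{AHKNV} still ends with this bound. Apers, Jeffery, Pass, and Walter~\cite{AJPW} proved that \emph{quantum} algorithms face no trade-off, and regarded a significant classical improvement as unlikely.

\subsection{Our Idea.}

Suppose that we can turn a bounded-degree graph $H$ into a bounded-degree graph $H'$ that is $b$ times smaller and has the same large components, such that a neighbour query to $H'$ costs $b^{1+\eps}$ queries to $H$. After $\log_b N$ such steps nothing is left, and a query at the top costs about $N^{1+\eps}$. If a step needs only $b^{\Oh(1)}$ bits and $b$ is polylogarithmic, we are done. The difficulty is the exponent $1+\eps$. It is natural to keep a random $1/b$ fraction of the vertices, the \emph{terminals}, and to join them by random walks. But on a path, a walk needs $b^2$ steps to get from one terminal to the next.

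We therefore first add shortcuts. Each vertex draws a random rank, and vertices of higher rank, which are rarer, may inspect larger balls. Two vertices of equal rank are joined when \emph{each} sees the other, so both can find the shortcut by themselves. The average cost per vertex is small, and we prove that every vertex ends up a few hops from a terminal.

Next, we replace each edge and shortcut by several arcs in both directions, and pair incoming with outgoing arcs at random. This splits an Eulerian multigraph into closed trails, which we cut at the terminals. The parts become the edges of $H'$. Unlike random walks, they can be followed from either end. They preserve connectivity because two trails that meet at a vertex are as likely to exchange their continuations as to keep them.

\subsection{Eulerian Graphs and Covering Walks.}

A connectivity test and a degree check recognise Eulerian multigraphs, directed or not. On a connected undirected graph, our algorithm can also write a closed walk that contains every edge and has length $\Oh(m^{1+\eps})$, within the same time and space. For a true Eulerian cycle we obtain a weaker bound, namely $\Oh(m^{2+\eps})$ time with polylogarithmic space (Corollary~\ref{c:euler}).

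\subsection{Related Work.}

Reingold~\cite{Reingold} decides undirected connectivity deterministically in logarithmic space, in polynomial time of large degree. Recursion on implicit, shrinking graphs goes back to Barnes and Ruzzo~\cite{BR} and to Nisan, Szemer\'edi, and Wigderson~\cite{NSW}. The lower bounds of Beame et al.~\cite{BBRRT} and Edmonds~\cite{Edmonds} concern graph automata with restricted pebbles. They do not apply to an algorithm that stores and hashes polylogarithmically many vertex names.

Our terminals descend from the landmarks of~\cite{BKRU}, although we never store them. Walks between terminals also define the vertex sparsifiers of Durfee, Gao, Goranci, and Peng~\cite{DGGP}. Our shortcuts come from the sampling hierarchy and the bunches of Thorup and Zwick~\cite{TZ}, which are known to yield hopsets~\cite{EN,HP}. Those hopsets contain edges that only one endpoint can afford to find, in particular the edges to pivots. We must do without such edges, and so need a different analysis. Adding random shortcuts to arbitrary graphs has also been studied for greedy routing~\cite{FG}. The exchange of continuations is the operation by which Hierholzer's algorithm fuses cycles.

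\subsection{Outline.}

Section~\ref{s:preliminaries} fixes the model and the parameters. Section~\ref{s:algorithm} describes the algorithm \textsc{Space-Efficient-Components}. Section~\ref{s:analysis} proves it correct, bounds its time and space, and derives the consequences for Eulerian graphs.

\section{Preliminaries.}
\label{s:preliminaries}

Let $[n]=\{1,\dots,n\}$. The input is an undirected multigraph $G$ with $n$ vertices and $m$ edges, and $N=n+2m\ge2$. We use a word RAM with $\Theta(\lg N)$-bit words. Vertices have names of $\Oh(\lg N)$ bits, which can be enumerated in $\Oh(N)$ time with $\Oh(1)$ words. Each edge, including each loop, consists of two \emph{half-edges} $(v,i)$ with $i\in[\deg(v)]$, and $\mate(v,i)$ is the other half of the same edge.

We assume that $\deg$ and $\mate$ take polylogarithmic time and space. In sorted arrays, binary search matches the $j$th copy of $u$ in the array of $v$ with the $j$th copy of $v$ in the array of $u$. In unsorted arrays without cross pointers, scanning does the same, and our running times are multiplied by the maximum degree. A directed graph is given by its incoming and outgoing half-edges, with the same operations.

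A graph is \emph{subcubic} if it is simple and has maximum degree at most three. A \emph{query} to such a graph returns the neighbours of a given vertex. Let $H_0$ have the vertices $(v,i)$ for $v\in V(G)$ and $0\le i\le\deg(v)$, where for $i\ge1$ we join $(v,i)$ to $(v,i-1)$ and to $\mate(v,i)$. Repeated edges are always merged. Then $H_0$ is subcubic, has $N$ vertices, and its components correspond to those of $G$.

\paragraph{Parameters.}
Fix an integer $h\ge12$. Let $\lambda\ge2$ be the smallest power of two such that
\begin{equation}\label{e:lambda}
  \lambda\ge100\lg N\quad\text{and}\quad\lambda\ge6\beta^h,
  \qquad\text{where }\beta=18(h+1)\lg\lambda .
\end{equation}
The second condition holds for all $\lambda\ge h^{6h}$, so $\lambda=\Oh(h^{6h}+\lg N)$. It also forces $\lambda>2^{90}$ and $\lambda\ge4(h+1)\lg\lambda$, which we use to absorb lower-order terms. Put
\[
  k=\lambda^{h+6},\qquad q=\lambda^{h+9},\qquad P=4\lambda^5 .
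\]
For constant $h$, all these numbers are polylogarithmic in $N$. Constants hidden in $k^{\Oh(1)}$ do not depend on $h$.

\paragraph{Randomness.}
A \emph{hash function} is a random map between strings of $\Oh(\lambda)$ bits whose values are uniform and $q$-wise independent. A random polynomial of degree less than $q$ over a binary field provides one that is stored in $k^{\Oh(1)}$ bits and evaluated in $k^{\Oh(1)}$ time. Different hash functions are drawn independently. If a deterministic procedure reads at most $q$ values of a hash function, even adaptively, then its result is distributed as under full independence, since each of its possible executions prescribes at most $q$ values.

\section{Space-Efficient Computation of Components.}
\label{s:algorithm}

\subsection{Conceptual Algorithm.}

We first describe one \emph{shrinking step}, which turns a subcubic graph $H$ into a subcubic graph $H'$. Distances in $H$ are denoted by $\dist$. The step uses $\lambda^2+2$ hash functions.

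\paragraph{Ranks and links.}
The first hash function gives every vertex a rank in $\{0,\dots,h\}$, with $\Pr[\rank(x)\ge j]=\lambda^{-j}$ for $0\le j\le h$. Let $\delta_j(x)$ be the distance from $x$ to the nearest vertex of rank at least $j$, or $\infty$ if none is reachable. Let
\[
  B_j(x)=\{y:\dist(x,y)<\delta_j(x)\}.
\]

\begin{definition}[Link]\label{d:link}
Distinct vertices $x,y$ are \emph{linked} if they are adjacent in $H$, or if they have the same rank $j<h$ and both $y\in B_{j+1}(x)$ and $x\in B_{j+1}(y)$. We write $\hop(x,y)$ for the distance in the graph of links.
\end{definition}

The graph of links is undirected and has the same components as $H$.

\begin{definition}[Regular ranks]\label{d:regular}
The ranks are \emph{regular} if, for every vertex $x$ and every $j\in[h]$, the ball $B_j(x)$ has fewer than $\lambda^{j+1}$ vertices, and fewer than $\lambda^2$ of them have rank $j-1$.
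\end{definition}

With regular ranks, each vertex has at most $\lambda^2+3\le2\lambda^2$ links.

\paragraph{Terminals.}
The \emph{weight} of $x$ is $w(x)=\lambda^{\rank(x)}$. It measures the cost of finding the links of $x$. The second hash function gives each vertex a uniform \emph{coin} in $[\lambda^h]$, and $x$ is a \emph{terminal} if its coin is at most $w(x)$. Let $A$ be the set of terminals. All vertices of rank $h$ are terminals, membership in $A$ is decided without any query, and
\begin{equation}\label{e:density}
  \Pr[x\in A]\le\sum_{j=0}^h\lambda^{-j}\lambda^{j-h}=(h+1)\lambda^{-h}.
\end{equation}

\paragraph{Segments.}
Let $D$ be the directed multigraph with $\lambda$ parallel arcs $(x,y,c)$, $c\in[\lambda]$, for each ordered pair of linked vertices $x,y$. Every vertex has equal in- and out-degree, which is at most $2\lambda^3$ if the ranks are regular. A \emph{transition system} $\sigma$ consists of a bijection $\sigma_x$ from the incoming to the outgoing arcs of each vertex $x$. It is thus a permutation of the arcs of $D$.

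\begin{definition}[Segment]
A \emph{segment} of $\sigma$ is a trail $e,\sigma(e),\sigma^2(e),\dots$ that begins with an arc leaving a terminal and stops at the first arc entering a terminal. It is \emph{light} if the distinct non-terminal vertices on it have total weight less than $\lambda^{h+1}$, and \emph{heavy} otherwise.
\end{definition}

Since $\sigma$ is a permutation, segments are arc-disjoint. Each arc leaving a terminal begins exactly one segment, and each arc entering a terminal ends exactly one.

We use $\lambda^2$ transition systems, called \emph{rounds}. Each round has its own hash function, which gives every arc a $\lambda$-bit \emph{key}. At a vertex $x$, we sort the incoming arcs by name and the outgoing arcs by key, with ties broken by name, and $\sigma_x$ matches the two lists in order.

\paragraph{The smaller graph.}
The vertex set of $H'$ is $A\times[P]$. To define its edges, suppose that the ranks are regular. At a terminal $a$ there are at most $\lambda^2\cdot4\lambda^3=P$ pairs of a round and an arc incident with $a$. We identify the $p$th such pair, in lexicographic order, with the vertex $(a,p)$. The graph $H'$ contains
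\begin{enumerate}
\item the path $(a,1),(a,2),\dots,(a,P)$ for each terminal $a$, and
\item for each segment of each round, an edge between the vertex that represents its first arc at its starting terminal and the vertex that represents its last arc at its final terminal.
\end{enumerate}
Each vertex lies on at most one edge of the second kind, so $H'$ is subcubic.

\begin{definition}[Successful step]\label{d:success}
The shrinking step \emph{succeeds} if the ranks are regular, all segments of all rounds are light, and the components of $H'$ are exactly the sets $(C\cap A)\times[P]$, where $C$ ranges over the components of $H$ that contain a terminal.
\end{definition}

\paragraph{The hierarchy.}
Let $L$ be the smallest integer with $\lambda^{(h-6)L}\ge10N$. For $0\le i<L$, let $H_{i+1}=H_i'$, using fresh hash functions, and write $V_i=V(H_i)$. The sets $V_i$ are defined whether or not the steps succeed. As $P\le\lambda^6\le\lambda^{h-6}$, we always have $|V_i|\le10N^2$ for $i<L$, and all names have $\Oh(\lambda)$ bits.

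Suppose that all steps succeed and that $V_L=\emptyset$. In each component of $H_i$ without a terminal, call the smallest vertex the \emph{leader}. We define parent pointers on the disjoint union of $V_0,\dots,V_{L-1}$:
\begin{itemize}
\item a leader has no parent;
\item the parent of a terminal $a\in V_i$ is $(a,1)\in V_{i+1}$;
\item the parent of any other $x\in V_i$ is its smallest neighbour in $H_i$ that is closer than $x$ to the set of terminals and leaders of $H_i$.
\end{itemize}
A pointer either raises the level, or keeps the level and lowers this distance. Hence the pointers form a forest $F$ whose roots are the leaders. We shall see that $F$ has one tree for each component of $G$.

\subsection{Space-Efficient Implementation.}
\label{ss:implementation}

Algorithm~\ref{alg:main} finds the leaders and walks around their trees. It stores the hash functions, but none of the graphs $H_i$ and not the forest $F$.

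\begin{algorithm}[tbh]
\caption{\textsc{Space-Efficient-Components}}\label{alg:main}
\hspace*{\algorithmicindent}\textbf{Input:} An undirected multigraph $G$ and an integer $h\ge12$.\\
\hspace*{\algorithmicindent}\textbf{Output:} The components of $G$, one after another.
\begin{algorithmic}[1]
\State Draw all hash functions until a draw is accepted; give up after $\lceil2\lg N\rceil$ draws.
\ForAll{$x\in V_0$}
  \State \Call{Scan}{$x,0$}
\EndFor
\Procedure{Scan}{$x,i$} \Comment{Called once for each $x\in V_i$.}
  \If{$x$ is a terminal of $H_i$}
    \ForAll{$p\in[P]$}
      \State \Call{Scan}{$(x,p),i+1$}
    \EndFor
  \ElsIf{$x$ is a leader of $H_i$}
    \State Begin a new component.
    \State Walk around the tree of $F$ rooted at $x$; on first reaching $(v,0)\in V_0$, write $v$.
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Accepting a draw.}
A draw is \emph{accepted} if $V_L=\emptyset$ and
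\[
  W:=\sum_{i<L}|V_i|\,k^i\ \le\ W^*:=20N(10N)^{12/(h-6)}.
\]
To test this, we enumerate the sets $V_i$ as \textsc{Scan} does, without looking for leaders, and stop as soon as a condition is violated. This takes $W^*k^{\Oh(1)}$ time.

\paragraph{Answering a query.}
We compute a ball $B_j(x)$ by breadth-first search, stopping before we expand a layer that contains a vertex of rank at least $j$. Only vertices of $B_j(x)$ are queried. To find the links of a vertex $x$ of rank $j<h$, we compute $B_{j+1}(x)$, and then $B_{j+1}(y)$ for every other vertex $y$ of rank $j$ in it. For rank $h$, we just query $x$.

The links of $x$ determine $\sigma_x$ and its inverse in every round. To answer a query to $H'$ at $(a,p)$, we find the links of $a$ and decode $p$. If it stands for a round and an arc, we follow that segment forwards or backwards to its other end $b$, and find the links of $b$ to name the neighbour. During this one query we keep all link lists that we compute, so none is computed twice. Queries to $H$ are answered recursively.

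\paragraph{Walking around a tree.}
A breadth-first search from $x\in V_i$ that stops at the first terminal either finds the distance from $x$ to the terminals, or exhausts the component and finds its leader. Doing this for all vertices within distance two of $x$ gives the parent and the children of $x$ in $H_i$. If $i\ge1$ and $x=(a,1)$, then $a$ is one more child. A depth-first traversal of a tree of $F$ therefore needs to remember only the current and the previous node.

The algorithm halts if it ever exceeds the time or space bound of Theorem~\ref{t:main}. We show that this does not happen when all steps succeed.

\section{Analysis.}
\label{s:analysis}

Subsection~\ref{ss:correctness} shows that a shrinking step succeeds with high probability and deduces correctness. Subsection~\ref{ss:complexity} bounds time and space, and Subsection~\ref{ss:consequences} returns to Eulerian graphs.

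\subsection{Proof of Correctness.}
\label{ss:correctness}

Up to and including Lemma~\ref{l:step}, we consider one shrinking step on a fixed subcubic graph $H$ with $\nu\le10N^2$ vertices.

\begin{lemma}\label{l:regular}
The ranks are regular with probability at least $1-2h\nu e^{-\lambda}$.
\end{lemma}
\begin{proof}
Fix $x$ and $j\in[h]$. List the component of $x$ by distance from $x$, with ties broken by name. Then $B_j(x)$ is a prefix of the list. Let $Y$ consist of the first $\lambda^{j+1}$ entries, or of all entries if there are fewer. The ranks on $Y$ are independent.

If $|B_j(x)|\ge\lambda^{j+1}$, then $Y$ has $\lambda^{j+1}$ vertices and none has rank at least $j$. This has probability at most $(1-\lambda^{-j})^{\lambda^{j+1}}\le e^{-\lambda}$. Otherwise $B_j(x)\subseteq Y$. If it then contains $\lambda^2$ vertices of rank $j-1$, the first $\lambda^2$ vertices of rank at least $j-1$ in $Y$ exist and all have rank exactly $j-1$. Conditioned on which vertices of $Y$ have rank at least $j-1$, this has probability at most $(1-1/\lambda)^{\lambda^2}\le e^{-\lambda}$. Now sum over $x$ and $j$.
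\end{proof}

The next lemma shows that the links bring every vertex close to a terminal. We approach a target in steps proportional to the remaining distance. Each step then takes place far from all vertices of high rank, where the vertices of the next lower rank see each other.

\begin{lemma}\label{l:hops}
Let the ranks be regular and let $0\le j\le h$. If $x$ and $y$ lie in the same component and $\dist(x,y)\le\delta_j(x)$, then $\hop(x,y)\le\beta^j$.
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$ we have $x=y$. Let $j\ge1$. We first prove that, for all vertices $z,z'$ and integers $t\ge1$,
\begin{equation}\label{e:onestep}
  \dist(z,z')=t\ \text{ and }\ \delta_j(z)\ge5t\quad\Longrightarrow\quad\hop(z,z')\le3\beta^{j-1}.
\end{equation}

\paragraph{Case 1.} \textit{$\delta_{j-1}(z)\ge t$ or $\delta_{j-1}(z')\ge t$.}
The induction hypothesis, applied from $z$ or from $z'$, gives $\hop(z,z')\le\beta^{j-1}$.

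\paragraph{Case 2.} \textit{Both values are less than $t$.}
Let $a$ and $a'$ be vertices of rank at least $j-1$ nearest to $z$ and $z'$, respectively. By induction, $\hop(z,a)$ and $\hop(z',a')$ are at most $\beta^{j-1}$. Both $a$ and $a'$ are at distance less than $2t$ from $z$, so $\delta_j(a)>3t$ and $\delta_j(a')>3t$. In particular, both have rank exactly $j-1$. Since $\dist(a,a')<3t$, they are equal or linked. Hence $\hop(z,z')\le2\beta^{j-1}+1$, which proves~\eqref{e:onestep}.

\medskip
Now fix a shortest path from $x$ to $y$. All its vertices other than $y$ lie in $B_j(x)$, so its length is less than $\lambda^{h+1}$. A vertex $z$ on the path at distance $s\ge1$ from $y$ satisfies $\delta_j(z)\ge\delta_j(x)-\dist(x,z)\ge s$. From $z$ we advance $t=\max\{1,\lfloor s/5\rfloor\}$ edges along the path. This costs one link if $t=1$, and at most $3\beta^{j-1}$ links by~\eqref{e:onestep} otherwise. As $t\ge s/9$ and $(8/9)^6<1/2$, we reach $y$ after at most $6(h+1)\lg\lambda=\beta/3$ advances. The total is at most $\beta^j$.
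\end{proof}

Call $X\subseteq A$ \emph{incomplete} if it is a non-empty proper subset of the terminals of one component of $H$. A segment \emph{crosses} $X$ if exactly one of its two ends is in $X$.

\begin{corollary}\label{c:path}
Let the ranks be regular and let $X$ be incomplete. There is a path of links $x_0,\dots,x_r$ with $x_0\in X$, $x_r\in A\setminus X$ and $r\le\lambda/2$, whose inner vertices are not terminals.
\end{corollary}
\begin{proof}
Vertices of rank $h$ are terminals, so the terminal nearest to any vertex $x$ of the component is at distance at most $\delta_h(x)$. By Lemma~\ref{l:hops}, we can assign to $x$ a terminal within $\beta^h$ links, with terminals assigned to themselves. Some edge of $H$ joins a vertex assigned to $X$ and a vertex assigned to $A\setminus X$. A shortest path of links from $X$ to $A\setminus X$ thus has length at most $2\beta^h+1\le\lambda/2$. By minimality, it has no inner terminal.
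\end{proof}

A transition system is \emph{uniform} if the bijections $\sigma_x$ are independent and uniformly random. We show that a short path across a cut makes it likely that a segment crosses the cut, whatever the rest of the graph looks like. The segment need not follow the path.

\begin{lemma}\label{l:cross}
Fix regular ranks, the set $A$, an incomplete set $X$, and a path as in Corollary~\ref{c:path}. In a uniform transition system, with probability at least $1/\lambda$, some segment containing a vertex of the path crosses $X$.
\end{lemma}
\begin{proof}
Call this event $C$, and let $Y=A\setminus X$. For $0\le i<r$, let $E_i$ be the event that one of the $\lambda$ arcs from $x_i$ to $x_{i+1}$ lies on a segment. The event $E_0$ is certain. For $0<i<r$, let $M_i$ be the event that $x_i$ lies both on a segment starting in $X$ and on a segment starting in $Y$. We claim that, for $0<i<r$,
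\begin{equation}\label{e:two}
  \Pr[E_{i-1}\setminus E_i]\le\frac1{\lambda+1}
  \qquad\text{and}\qquad
  \Pr[M_i\setminus C]\le\Pr[C].
\end{equation}

Write $x=x_i$ and condition on all bijections other than $\sigma_x$. A \emph{piece} is a trail that starts with an arc leaving $A\cup\{x\}$ and follows $\sigma$ until it first enters $A\cup\{x\}$. The pieces do not depend on $\sigma_x$. Every arc leaving $x$ begins one piece, and every arc entering $x$ ends one. So the number $g$ of pieces from $A$ to $x$ equals the number of pieces from $x$ to $A$. Call the first arcs of the latter pieces \emph{exits}. There are exactly $g$ segments through $x$. Each consists of a piece from $A$ to $x$, some pieces from $x$ to $x$, and a piece that begins with an exit.

For the first bound, note that $E_{i-1}$ implies $g\ge1$. Follow the $g$ segments one after another, revealing values of $\sigma_x$ when they are needed. Each value is uniform among the outgoing arcs not revealed before. Hence the revealed arcs form a prefix of a uniformly random ordering of the arcs leaving $x$, and this prefix contains all exits. Fix an exit $f$. If $E_i$ fails, then $f$ is not one of the $\lambda$ arcs from $x$ to $x_{i+1}$, and it precedes all of them in the ordering. This has probability at most $1/(\lambda+1)$.

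For the second bound, $M_i$ holds exactly if there are a piece from $X$ to $x$ and a piece from $Y$ to $x$, which the conditioning decides. If so, fix such pieces and let $e,e'$ be their last arcs. For every $\sigma_x$, they lie on different segments. Exchanging the values $\sigma_x(e)$ and $\sigma_x(e')$ is an involution on the choices of $\sigma_x$, and it exchanges the parts of these two segments after $e$ and $e'$. If $C$ fails, the segments run from $X$ to $X$ and from $Y$ to $Y$, so after the exchange both cross $X$. Thus $C$ holds for at least as many choices of $\sigma_x$ as it fails for. Averaging over the conditioning proves~\eqref{e:two}.

By the first bound, all the events $E_i$ hold with probability at least $1-r/(\lambda+1)\ge1/2$. Suppose that they hold and that $C$ fails. Let $T_i$ be a segment with an arc from $x_i$ to $x_{i+1}$. Then $T_0$ starts at $x_0\in X$. The segment $T_{r-1}$ ends at $x_r\in Y$ and does not cross $X$, so it starts in $Y$. Hence, for some $0<i<r$, the segment $T_{i-1}$ starts in $X$ and $T_i$ starts in $Y$. Both contain $x_i$, so $M_i$ holds. Therefore
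\[
  \frac12\ \le\ \Pr[C]+\sum_{0<i<r}\Pr[M_i\setminus C]\ \le\ r\Pr[C],
\]
and $\Pr[C]\ge1/(2r)\ge1/\lambda$.
\end{proof}

Segments are cheap to follow because expensive vertices are proportionally more likely to be terminals.

\begin{lemma}\label{l:light}
Fix regular ranks and any transition system. Over the choice of the coins, the probability that some segment is heavy is at most $\eta:=2\lambda^3\nu e^{-\lambda}$.
\end{lemma}
\begin{proof}
For an arc $f$, list the distinct heads of $f,\sigma(f),\sigma^2(f),\dots$ in order of appearance. Let $Z_f$ be the shortest prefix of total weight at least $\lambda^{h+1}$, if there is one. This set does not depend on the coins and has at most $\lambda^{h+1}\le q$ elements. It therefore avoids $A$ with probability $\prod_{x\in Z_f}(1-w(x)\lambda^{-h})\le e^{-\lambda}$. If a heavy segment begins with $f$, then $Z_f$ exists and avoids $A$. There are at most $2\lambda^3\nu$ arcs.
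\end{proof}

\begin{lemma}\label{l:step}
The shrinking step succeeds with probability at least $1-N^{-10}$.
\end{lemma}
\begin{proof}
Fix regular ranks. The transition systems of the rounds do not depend on the coins. By Lemma~\ref{l:light}, some round has a heavy segment with probability at most $\lambda^2\eta$.

Call $A$ \emph{typical} if, given $A$, a uniform transition system has a heavy segment with probability at most $1/(4\lambda)$. By Lemma~\ref{l:light} and Markov's inequality, $A$ is typical except with probability $4\lambda\eta$. Fix a typical $A$.

We claim that, for each fixed incomplete set $X$, a given round has a segment crossing $X$ with probability at least $1/(2\lambda)$. Take the path of Corollary~\ref{c:path}, and let $C'$ be the event that a \emph{light} segment containing one of its vertices crosses $X$. To decide $C'$, consider each of the at most $4\lambda^4$ arcs incident with the path. Follow $\sigma$ from it in both directions up to the next terminals, and give up if the trail closes or the distinct non-terminals met reach weight $\lambda^{h+1}$. This inspects at most $\lambda^{h+1}$ bijections per arc, and so at most $4\lambda^4\cdot\lambda^{h+1}\cdot2\lambda^3\le q$ keys in total. Hence $C'$ has the same probability as with fully independent keys.

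Fully independent keys with random tie-breaking give a uniform transition system. By~\eqref{e:lambda}, the probability of any tie is at most $(2\lambda^3\nu)^2\,2^{-\lambda}\le1/(4\lambda)$. Since $A$ is typical, Lemma~\ref{l:cross} gives
\[
  \Pr[C']\ \ge\ \frac1\lambda-\frac1{4\lambda}-\frac1{4\lambda}\ =\ \frac1{2\lambda},
\]
as claimed.

Now reveal the rounds in order. After $\rho$ rounds, partition $A$ into the classes connected by the segments revealed so far, ignoring directions. Each class lies in one component of $H$. Let $\Phi_\rho$ be the number of incomplete classes. The next round is independent of the partition, so it crosses each incomplete class with probability at least $1/(2\lambda)$. The crossed classes merge in groups of at least two, as in Bor\r{u}vka's algorithm. Hence $\Ex[\Phi_{\rho+1}]\le(1-\frac1{4\lambda})\Ex[\Phi_\rho]$, and $\Pr[\Phi_{\lambda^2}>0]\le\nu e^{-\lambda/4}$. If $\Phi_{\lambda^2}=0$, the components of $H'$ are as Definition~\ref{d:success} requires.

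Together with Lemma~\ref{l:regular} and~\eqref{e:lambda}, the total probability of failure is at most
\[
  2h\nu e^{-\lambda}+(\lambda^2+4\lambda)\eta+\nu e^{-\lambda/4}\ \le\ 2\nu e^{-\lambda/4}\ \le\ N^{-10}.\qedhere
\]
\end{proof}

We now turn to the whole hierarchy.

\begin{lemma}\label{l:accept}
A draw is accepted with probability at least $4/5$.
\end{lemma}
\begin{proof}
By~\eqref{e:density}, $\Ex|V_{i+1}|\le P(h+1)\lambda^{-h}\,\Ex|V_i|\le\lambda^{6-h}\,\Ex|V_i|$. So $\Ex|V_i|\le N\lambda^{-(h-6)i}$, and in particular $\Ex|V_L|\le1/10$. Since $k=\lambda^{h+6}$ and $\lambda^{(h-6)(L-1)}<10N$,
\[
  \Ex[W]\ \le\ N\sum_{i<L}\lambda^{12i}\ \le\ 2N\lambda^{12(L-1)}\ \le\ W^*/10 .
\]
Apply Markov's inequality to $|V_L|$ and to $W$.
\end{proof}

\begin{theorem}\label{t:correct}
With probability at least $1-N^{-3}$, \textsc{Space-Efficient-Components} accepts a draw in which all shrinking steps succeed. In that case, when run to completion, it lists the components of $G$ and writes each vertex exactly once.
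\end{theorem}
\begin{proof}
All draws are rejected with probability at most $5^{-2\lg N}\le N^{-4}$. Within a draw, we apply Lemma~\ref{l:step} to each step, conditioned on successful earlier steps. The probability that any step of any draw fails is at most $\lceil2\lg N\rceil\,L\,N^{-10}\le N^{-4}$. This proves the first statement.

Suppose that all steps succeed and $V_L=\emptyset$. A component of $G$ corresponds to a component $C_0$ of $H_0$. As long as $C_i$ contains a terminal, Definition~\ref{d:success} gives it one successor $C_{i+1}$ in $H_{i+1}$. Every component of every $H_i$ lies in exactly one such chain, and each chain ends in a component without terminals. Parent pointers stay inside a chain, and a chain has exactly one leader. So the union of a chain is one tree of $F$. The procedure \textsc{Scan} meets its leader once, and the walk around the tree writes exactly the vertices $v$ with $(v,0)\in C_0$, once each.
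\end{proof}

\subsection{Space and Time Complexity.}
\label{ss:complexity}

\begin{lemma}\label{l:query}
If a shrinking step succeeds, a query to $H'$ takes at most $k$ queries to $H$, and $k^{\Oh(1)}$ further time and space. At the same cost, given an edge between $(a,p)$ and $(b,p')$ in $H'$, we can find a path from $a$ to $b$ in $H$ with fewer than $k$ edges.
\end{lemma}
\begin{proof}
For a vertex $x$ of rank $j<h$, we compute fewer than $\lambda^2$ balls with fewer than $\lambda^{j+2}$ vertices each. So the links of any vertex $x$ cost at most $\lambda^4w(x)$ queries. A query to $H'$ computes the links of at most two terminals and of the distinct inner vertices of one light segment. This takes at most $\lambda^4(2\lambda^h+\lambda^{h+1})\le k$ queries. The segment repeats no arc, so its length is $k^{\Oh(1)}$, and the remaining work is polynomial in $k$.

For the second statement, let $a\ne b$, so that the edge comes from a segment. The vertices queried to find the links of $x$ induce a connected subgraph of $H$ containing $x$. Every vertex linked to $x$ is in this subgraph or is adjacent to $x$. Hence all the vertices queried along the segment induce a connected subgraph that contains $a$ and $b$. It has at most $k$ vertices, and we know its edges.
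\end{proof}

\begin{theorem}\label{t:main}
Let $h\ge12$ and $N=n+2m$. For some $S=(h^h+\lg N)^{\Oh(h)}$, the algorithm \textsc{Space-Efficient-Components} uses at most $S$ bits of working memory, runs in time $N^{1+12/(h-6)}\cdot S$, and lists the components of $G$ correctly with probability at least $1-N^{-3}$. In particular, it achieves
\begin{enumerate}
\item $\Oh(N^{1+\eps})$ time and $(\lg N)^{\Oh(1/\eps)}$ bits, for every fixed $0<\eps\le1$; and
\item $N^{1+o(1)}$ time and $N^{o(1)}$ bits.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider the event of Theorem~\ref{t:correct}. Let $\tau_i$ be the time for a query to $H_i$. Then $\tau_0\le k^{\Oh(1)}$, and $\tau_{i+1}\le k\tau_i+k^{\Oh(1)}$ by Lemma~\ref{l:query}. So $\tau_i\le k^{i+\Oh(1)}$. Note that the local work is added at each level; only the number of queries is multiplied.

A search from $x\in V_i$ for the nearest terminal queries only vertices of $B_h(x)$, of which there are fewer than $\lambda^{h+1}$. This includes the case of a component without terminals. So $\Oh(k)$ queries to $H_i$ tell whether $x$ is a leader and give its neighbours in $F$. Each $x\in V_i$ is scanned once. It is visited $\Oh(1)$ times by a tree walk, since $F$ has bounded degree. Including the acceptance tests, the total time is
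\[
  W^*k^{\Oh(1)}+\sum_{i<L}|V_i|\,k^{i+\Oh(1)}\ =\ N^{1+12/(h-6)}\,k^{\Oh(1)}.
\]

The memory holds $L(\lambda^2+2)$ hash functions, the stack of \textsc{Scan}, the state of one tree walk, and at most one active query per level. As $L\le k$, this is $k^{\Oh(1)}=(h^h+\lg N)^{\Oh(h)}$ bits. Outside the event of Theorem~\ref{t:correct}, the bounds hold because the algorithm halts on reaching them.

For the first special case, take $h=6+\lceil24/\eps\rceil$. For the second, take $h=12+\lfloor\lg\lg N\rfloor$.
\end{proof}

\subsection{Consequences.}
\label{ss:consequences}

Throughout this subsection, $0<\eps\le1$ is fixed, and all algorithms use $(\lg N)^{\Oh(1/\eps)}$ bits and err with probability $\Oh(1/N)$.

\begin{corollary}\label{c:decide}
In $\Oh(N^{1+\eps})$ time, we can decide $s$--$t$ connectivity and bipartiteness in an undirected multigraph, and count its components. In the same time, we can decide whether a directed or undirected multigraph is Eulerian.
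\end{corollary}
\begin{proof}
For connectivity and counting, inspect the output of Algorithm~\ref{alg:main} as it is produced. The graph $G$ is bipartite exactly if its bipartite double cover has twice as many components as $G$, and $\deg$ and $\mate$ for the double cover reduce directly to those of $G$. A multigraph without isolated vertices is Eulerian exactly if its underlying undirected graph is connected and all degrees are even or, in the directed case, balanced.
\end{proof}

\begin{corollary}\label{c:walk}
Given a connected undirected multigraph, we can write in order, in $\Oh(m^{1+\eps})$ time, a closed walk that contains every edge.
\end{corollary}
\begin{proof}
The name of each node of $F$ starts with a vertex of $G$, which we call its \emph{anchor}. We turn each step of the walk around the single tree of $F$ into a walk in $G$ between the two anchors. A step between levels keeps the anchor and writes nothing. A step along an edge of $H_0$ writes the corresponding edge of $G$ if the anchor changes. A step along an edge of $H_i$ with $i\ge1$ is replaced by the path in $H_{i-1}$ from Lemma~\ref{l:query}, whose edges are treated recursively. This involves at most $k^{i-j}$ edges of $H_j$ for each $j\le i$, and so takes $k^{i+\Oh(1)}$ time and $k^{\Oh(1)}$ bits. The bounds of Theorem~\ref{t:main} are therefore unchanged. Finally, on first reaching a half-edge $(v,i)\in V_0$, we traverse its edge and return along it.
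\end{proof}

The last corollary combines Theorem~\ref{t:main} with the known method of fusing closed trails along a spanning tree~\cite{AV}. With random walks as the connectivity test, the same method takes $\tOh(m^3)$ time.

\begin{corollary}\label{c:euler}
An Eulerian cycle of a directed or undirected Eulerian multigraph without isolated vertices can be written in order in $\Oh(m^{2+\eps})$ time.
\end{corollary}
\begin{proof}
At each vertex $v$, pair the $i$th incoming with the $i$th outgoing half-edge or, in the undirected case, half-edge $2i-1$ with half-edge $2i$. Call this pair the $i$th \emph{passage} of $v$. The passages split the edges into closed trails. In the undirected case, orient each trail so that its smallest half-edge is outgoing. The orientation at a given passage is found by one walk along its trail.

Form a graph on the passages, with one edge for each edge of $G$ and with a \emph{switch} between any two consecutive passages of the same vertex. Call a switch \emph{chosen} if its ends are not connected by edges of $G$ and lexicographically earlier switches. This is one connectivity test in an implicit graph with $m$ vertices and maximum degree at most four. The chosen switches form a spanning tree on the set of closed trails.

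The chosen switches divide the passages of each vertex into intervals. On arriving at a passage, we leave through the cyclically next passage of its interval. To see that this gives an Eulerian cycle, apply the rule to one interval at a time. Since the chosen switches form a tree on the original trails, the passages of the next interval lie on distinct current trails, and the rule fuses these into one. At the end a single trail remains.

An interval of length $\ell$ causes $\Oh(\ell)$ tests over all $\ell$ arrivals. In total we make $\Oh(m)$ connectivity tests, each with error probability $\Oh(m^{-3})$, and $\Oh(m)$ orientation walks.
\end{proof}

\section{Conclusion.}
\label{s:conclusion}

Polylogarithmic working memory suffices to find the components of an undirected graph in time $\Oh(N^{1+\eps})$, for every fixed $\eps>0$. The quadratic time--space product of the earlier algorithms is therefore not inherent in the problem.

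The algorithm is randomised, and its constants are far too large for practical use. It remains open whether the same bounds can be reached deterministically, or on unsorted adjacency arrays of large degree without cross pointers. We also do not know whether $\Oh(\lg N)$ bits suffice for time $\Oh(N^{1+\eps})$, or whether polylogarithmic space suffices for time $\tOh(N)$, as asked by Kosowski~\cite{Kosowski}.

\end{document}
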